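# A short proof that PHP is hard for small-depth Frege

Claude

*Autonomous unpublished manuscript*

**Abstract.** Håstad proved that depth-$d$ Frege refutations of the functional and onto Pigeon Hole Principle on the odd $n\times n$ grid need size exponential in $n^{1/(2d-1)}/(\log n)^{O(1)}$. We give a short, self-contained proof of this theorem and of its companion on the number of lines. The bounds also improve. The size must be exponential in $n^{1/d}$, and if every line has size at most $M$, the number of lines must be exponential in $n/O(\log M)^{d}$. The main idea is to separate the geometry from the randomness. The geometry is handled by a fixed embedding, after which a restriction is just a uniformly random matching with prescribed edge counts.

## 1. Introduction

A chess board with odd side length and white corners has more white squares than black ones, so it cannot be covered by dominoes. Calling the white squares pigeons and the black squares holes makes this a special case of the Pigeon Hole Principle (PHP). Each pigeon has at most four holes to choose from, and the assignment is required to be a bijection. These extra assumptions only help a refutation, so lower bounds for the board carry over to the general PHP.

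The natural refutation counts the squares, and formulas of small depth are poor at counting. We ask how large a Frege refutation must be when all its formulas have depth at most $d$.

**Previous work.** Haken [8] showed that the PHP is hard for resolution, which is the case $d=1$. Domino problems were treated in resolution by Alekhnovich [2] and by Dantchev and Riis [4]. Ajtai [1] obtained superpolynomial bounds for the PHP at every constant depth. Krajíček, Pudlák and Woods [13] and Pitassi, Beame and Impagliazzo [15] made these bounds exponential, but their results say nothing beyond depth $O(\log\log n)$.

Larger depths were first reached for Tseitin formulas, by Pitassi, Rossman, Servedio and Tan [17] and then by Håstad [6]. Pitassi, Ramakrishnan and Tan [16] proved stronger bounds on the number of lines when each line is short, and Håstad and Risse [9] sharpened both kinds of results.

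The closest earlier work is Håstad's paper [7], which obtains such bounds for the PHP on the grid. For $d=O(\log n/\log\log n)$ it shows that the size is exponential in $n^{1/(2d-1)}$, and that a refutation with lines of size $M$ has a number of lines exponential in $n/(\log M)^{2d-1}$. Both exponents lose factors of $\log n$.

**Our results.** We reprove both theorems of [7], using no outside results. For an absolute constant $C$ and every $d\ge1$, a depth-$d$ refutation of size $S$ satisfies
$$n\le (C\log S)^d .$$
If it has $N$ lines, each of size at most $M$, then
$$n\le C^d(\log M)^{d-1}\log(MN).$$
These are Theorems 5.1 and 7.1, and each implies its counterpart in [7].

**Multi-switching.** The bound on lines needs a switching lemma for many formulas at once. Such lemmas are due to Håstad [5] and to Impagliazzo, Matthews and Paturi [10], and we apply ours in the manner of [16, 9, 7]. A reader who only wants the size bound can stop after Section 5.

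**Techniques used.** We keep the usual plan of applying $d$ restrictions and representing formulas by shallow decision trees, the $t$-evaluations of [13, 19]. From [6, 7] we take the idea of offering many candidates for each vertex of the smaller instance and keeping one alive. Three changes shorten the proof.

First, we do the routing once and deterministically. We pass to a grid with two layers, in which wires can cross. Inside it we embed a blow-up of a smaller two-layer grid, where vertices have become clouds and edges have become complete bipartite graphs. A restriction is a uniformly random matching of the blow-up with exactly $w$ edges between any two adjacent clouds. There are no unlucky choices to discard, so the concentration bounds, the Fourier argument and the almost bijections of [7] are not needed.

Second, we analyze this restriction directly. We use Razborov's encoding [18], in its standard form for matchings [3, 19], but give the decoder a *random extension* of the restriction. In the extension, each added edge is hidden among $w$ others. This replaces the partial restrictions of [7] and the comparison of their probabilities. Decoding from a random completion is an idea of Kelley [11], who used it for Boolean restrictions, and Lyu [14] carried it over to multi-switching.

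Third, our decision trees keep all their paths, including hopeless ones. We need to extend matchings only in the last step, and there we move to a complete bipartite graph, where extension is trivial. This removes local consistency, and with it the signatures and the appendix on tilings in [7].

**Outline of the paper.** Section 2 sets up trees and evaluations, and Section 3 describes the graphs and restrictions. Section 4 proves the switching lemma, from which Section 5 derives the size bound. Sections 6 and 7 do the same for multi-switching and the number of lines. Section 8 has some closing remarks.

## 2. Preliminaries

We write $[n]=\{1,\dots,n\}$ and take logarithms to base 2. Our graphs are finite and simple and have no isolated vertices.

### 2.1 The formula to refute

Let $n$ be odd. A node $(a,b)$ of the grid $[n]^2$ is white if $a+b$ is even and black otherwise. The formula $\mathrm{PHP}_n$ has a variable $x_e$ for each grid edge $e$. Its axioms at a node $u$ are the clause $\bigvee_{e\ni u}x_e$ and the clauses $\neg x_e\lor\neg x_f$ for distinct edges $e,f$ at $u$.

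### 2.2 Frege proofs

Formulas are built from variables and the constants $0,1$ using $\neg$ and binary $\lor$. Size is the number of symbols. The *disjuncts* of $F\lor F'$ are those of $F$ together with those of $F'$, and any other formula is its own only disjunct.

Variables and constants have depth 0, and negation does not change the depth. The depth of a disjunction is one more than the largest depth of its disjuncts. Thus clauses have depth 1. Charging for negations as well would only make the lower bounds easier.

We fix any finite set of sound schematic rules, for example those of [7]. Constants may depend on this set. A *derivation* is a sequence of lines, each of which is an axiom or follows from earlier lines by a rule. A *refutation* is a derivation that contains the line $0$. Deriving both $F$ and $\neg F$ is no easier, as we may include the rule $p,\neg p\vdash 0$.

We also fix an integer $c\ge3$ that bounds the size of every axiom and the total size of the formulas in every rule.

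### 2.3 Decision trees and partial matchings

Matchings are partial unless we call them perfect. We write $V(\alpha)$ for the set of vertices covered by $\alpha$. Two matchings are *compatible* if their union is a matching.

In a *decision tree* on a graph $G$, each inner node queries a vertex and has one child for each edge at that vertex. Queries may be repeated. To run a tree $T$ on a matching $\alpha$, answer each query by the edge of $\alpha$ at the queried vertex. If we reach a leaf, $T(\alpha)$ is its label. If we meet a vertex that $\alpha$ does not cover, $T(\alpha)$ is undefined. We write $\simeq$ between two values that are equal or both undefined.

A *branch* is a path from the root to a leaf whose answers form a matching, and we identify it with that matching. A *$b$-branch* is a branch with label $b$. So $T(\alpha)=b$ exactly when $\alpha$ contains a $b$-branch, and a defined value persists when $\alpha$ is extended.

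We move between graphs by the following variant of a matching minor.

**Definition 2.1.** An *embedding* $R$ of $H$ in $G$ consists of

- pairwise disjoint sets $W_u$ of vertices of $G$, one for each vertex $u$ of $H$;
- a perfect matching $R_0$ of the vertices of $G$ outside these sets;
- for each edge $e=uv$ of $H$, a perfect matching $R_e$ of $W_u\cup W_v$ in $G$.

It maps a matching $\alpha$ of $H$ to the matching $R(\alpha)=R_0\cup\bigcup_{e\in\alpha}R_e$ of $G$.

**Lemma 2.2.** *For every tree $T$ on $G$ there is a tree $T|_R$ on $H$, of no larger depth, such that $T|_R(\alpha)\simeq T(R(\alpha))$ for all matchings $\alpha$ of $H$.*

*Proof.* Simulate $T$. A query outside all the sets $W_u$ is answered by $R_0$. For a query in $W_u$, query $u$, receive an edge $e$, and answer by $R_e$. The two runs get stuck at the same time, since $R(\alpha)$ covers a vertex of $W_u$ exactly when $\alpha$ covers $u$. ∎

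### 2.4 $t$-evaluations

**Definition 2.3.** A *$t$-evaluation* on $G$ of a set of formulas assigns a tree $T_F$ on $G$ to each of their subformulas $F$ and to each variable of $\mathrm{PHP}_n$. The trees have depth at most $t$ and labels in $\{0,1\}$, and the following holds for every matching $\alpha$ of $G$.

1. If $T_x(\alpha)$ is defined for all variables $x$ of an axiom, then these values satisfy the axiom.
2. The tree of a constant is one leaf labeled by that constant, and $T_{\neg F}$ is $T_F$ with its labels negated.
3. If $T_F(\alpha)$ is defined, then it equals 1 if and only if $T_E(\alpha)=1$ for some disjunct $E$ of $F$.

Condition 3 is trivial unless $F$ is a disjunction. It implies that
$$T_{F\lor F'}(\alpha)=T_F(\alpha)\lor T_{F'}(\alpha)\quad\text{whenever all three values are defined.}\tag{1}$$
By Lemma 2.2, an embedding $R$ of $H$ in $G$ turns a $t$-evaluation on $G$ into one on $H$, with trees $T_F|_R$.

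We need one standard fact about evaluations, in a form that allows each line to have its own (compare [19, 7]).

**Lemma 2.4.** *Suppose that each line of a derivation has a $t$-evaluation on the complete bipartite graph $K_{ct+1,ct}$, and that all these evaluations give the same trees to the variables. Then the derivation is not a refutation.*

*Proof.* A matching with at most $(c-1)t$ edges can be extended, by at most $t$ edges, so that a given tree of depth at most $t$ becomes defined. Just run the tree, and match each uncovered vertex that is queried to any uncovered vertex on the other side.

We first show that if $F$ has trees $T_F$ and $T'_F$ in two of the evaluations, then they agree wherever both are defined. We use induction on $F$, and only disjunctions need an argument. Suppose that $T_F(\alpha)=1$ and $T'_F(\alpha)=0$. We may take $\alpha$ to be the union of two branches, so that $|\alpha|\le 2t$. Some disjunct $E$ has $T_E(\alpha)=1$. Extend $\alpha$ so that $T'_E(\alpha)$ is defined. By induction this value is 1, which contradicts condition 3 for $T'_F$.

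Now suppose that the tree of some line, in the evaluation of that line, has a 0-branch $\alpha$. Take the first such line. If it is an axiom, extend $\alpha$ so that the trees of all its subformulas are defined. Conditions 1 and 2, together with (1), give the line the value 1, a contradiction.

Otherwise the line is the conclusion of an instance of a rule. For each premise and for the conclusion, consider the trees that its evaluation assigns to the instances of the subformulas of its scheme. There are at most $c$ trees in total, so we can extend $\alpha$ to make them all defined. By the agreement shown above, each variable of the rule receives a single truth value. By condition 2 and (1), each of these lines receives the resulting truth value of its scheme. The premises receive 1 and the conclusion receives 0, contradicting soundness.

Hence no line has a 0-branch, and in particular no line is the constant $0$. ∎

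## 3. Restrictions

We first replace the board by a two-layer grid $B_k$. This is done only once. Each step of the later induction then passes from a large two-layer grid to a blow-up of a smaller one by a fixed embedding, and from there to the smaller grid by a random embedding.

### 3.1 The two-layer grid

Call the points of $[k]^2$ *cells*. Each cell has a *horizontal site* and a *vertical site*. Two sites are neighbors if they belong to the same cell, or are the horizontal sites of horizontally adjacent cells, or are the vertical sites of vertically adjacent cells.

The bipartite graph $B_k$ has one pigeon and one hole at each site. Each pigeon is joined to the holes at its own site and at the neighboring sites. In addition, cell $(1,1)$ has an *extra pigeon*, joined only to the hole at the horizontal site of that cell.

All degrees in $B_k$ are at most 4. For adjacent cells $z,z'$ there is exactly one edge from a pigeon of $z$ to a hole of $z'$, and we denote it by $z\to z'$.

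The next lemma uses a small version of the bricks and dents of [7]. Encoding a flow by dominoes that cross the borders between regions goes back to [4].

**Lemma 3.1.** *If $n>6k$, then the formulas of depth 0 have a 10-evaluation on $B_k$.*

*Proof.* Cut $\{2,\dots,6k+1\}^2$ into $6\times6$ *bricks*, one for each cell. The two middle nodes on each side of a brick are its *ports*. One of them is white and the other black.

Suppose that we remove at most one port from each side of a brick, and equally many ports of each color. Call these the *dents*. We claim that the rest of the brick has a perfect matching. The boundary of the brick is an even cycle. If there are no dents, or their colors alternate around this cycle, then what remains of it is an even cycle or a union of paths with evenly many nodes. We then match the boundary and the inner $4\times4$ square separately.

Otherwise the dents come in the cyclic order white, white, black, black. Exactly two of the boundary paths have an odd number of nodes, one with black ends and one with white ends. These ends are next to ports, so they are not corners. Match one end of each of the two paths into the inner square, which loses one node of each color. The inner square has a Hamiltonian cycle, and these two nodes cut it into even paths (this is Gomory's classical argument). The claim follows. Fix one perfect matching for each such set of dents.

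Call the nodes outside all bricks the *frame*. Let $e_0$ be the edge from the black port on the left side of brick $(1,1)$ to the frame. The frame without its white node on $e_0$ has a perfect matching, which we fix. Indeed, its part in $[6k+1]^2$ is a path with white ends from which one white node has been removed. The rest consists of two rectangles, each with a side of even length $n-6k-1$.

For adjacent cells $z,z'$, let $e(z,z')$ be the grid edge from a white port of brick $z$ to a black port of brick $z'$. Given a matching $\alpha$ of $B_k$, call this edge *used* if $\alpha$ contains $z\to z'$ but not $z'\to z$. The edge $e_0$ is always used. The dents of a brick are now its ports on used edges, so each side has at most one.

Suppose that $\alpha$ covers all vertices of cell $z$. Then $\alpha$ has equally many edges of the forms $z\to z'$ and $z'\to z$, except that for $z=(1,1)$ it has one more of the first form. This surplus is offset by $e_0$. So brick $z$ has equally many dents of each color, and these are determined by the edges of $\alpha$ at cell $z$.

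The tree of $x_e$ queries all vertices in the cells of the at most two bricks that $e$ touches. It answers 1 if $e$ is used, or belongs to the fixed matching of the frame, or belongs to the fixed matching of one of these bricks with its dents. Its depth is at most 10. At a node of the frame, or of a brick whose cell is covered, this rule selects exactly one edge. Hence condition 1 holds. Constants and negations get their trees from condition 2. ∎

### 3.2 Wires

We now give each pigeon of a graph one horizontal wire and each hole one vertical wire. All routes from a vertex share its wire, much as paths from a common center overlap in [6, 9].

**Lemma 3.2.** *Let $H$ be a bipartite graph of pigeons and holes, placed in the cells of $[k]^2$ so that the ends of every edge lie in equal or adjacent cells. Suppose that each cell has at most $\Delta$ pigeons and as many holes as pigeons, except that cell $(1,1)$ has one hole fewer. Then $H$ embeds in $B_{3\Delta k}$.*

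*Proof.* Pair the pigeons and holes of $H$ within each cell, regardless of adjacency, and give the pairs of a cell distinct numbers in $[\Delta]$. The unpaired pigeon counts as pair number 1 of cell $(1,1)$.

Cut $[3\Delta k]^2$ into $k^2$ *super-squares* of side $3\Delta$. Both members of pair $i$ of cell $(a,b)$ have their *home* at position $(j,j)$ of super-square $(a,b)$, where
$$j=i+\Delta\cdot\big((a+b-2)\bmod 3\big).$$
In particular, the unpaired pigeon has home $(1,1)$.

The *wire* of a pigeon consists of the horizontal sites in the row of its home, within its own super-square and the adjacent ones to the left and right. The wire of a hole consists of the vertical sites in the column of its home, within its own super-square and the adjacent ones above and below. Two pigeons with homes in the same row have the same $b$ and $i$, and their values of $a$ differ by a nonzero multiple of 3. So their wires are disjoint, and the same holds for holes.

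For a pigeon $p$ of $H$, let $W_p$ consist of all vertices at the sites of its wire, except the hole at its home. For a hole $q$, define $W_q$ in the same way, omitting the pigeon at its home.

The matching $R_0$ joins the two omitted vertices at the home of each pair. At $(1,1)$ it joins the omitted hole to the extra pigeon. At each site outside all wires, it joins the pigeon to the hole.

Finally, let $pq$ be an edge of $H$, with $p$ in cell $(a,b)$ and $q$ in cell $(a',b')$. Their wires cross in super-square $(a',b)$. Consider the path of sites that follows the wire of $p$ from its home to the crossing, changes layer, and follows the wire of $q$ to its home. In $R_{pq}$, the pigeon at each site of this path except the last flies to the hole at the next site. At every other site of the two wires, the pigeon takes the hole at its own site. This is a perfect matching of $W_p\cup W_q$. ∎

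### 3.3 Clouds and random restrictions

Let $G$ have maximum degree at most 4, and let $w\ge1$ be an integer. The *blow-up* $G^w$ replaces each vertex $u$ by a *cloud* of $w\deg(u)+1$ vertices. It replaces each edge $uv$ by all edges between the two clouds, and we say that these lie *above* $uv$.

**Lemma 3.3.** *The graph $B_k^w$ embeds in $B_{36wk}$, and $K_{m+1,m}$ embeds in $B_{3(m+1)}$.*

*Proof.* In each cell of $B_k$, the pigeons and the holes have the same total degree. So blowing up preserves the difference between their numbers. A cell of $B_k^w$ has at most $2(4w+1)+(w+1)\le12w$ pigeons, and Lemma 3.2 applies. For $K_{m+1,m}$, use the same lemma with a single cell. ∎

**Definition 3.4.** A *restriction* is a matching $\rho$ of $G^w$ with exactly $w$ edges above each edge of $G$. A *random restriction* is chosen uniformly among these.

A restriction leaves exactly one vertex $u^\rho$ uncovered in the cloud of each $u$. We call this vertex *live*. For a matching $\alpha$ of $G$, put
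$$\alpha^\rho=\{u^\rho v^\rho: uv\in\alpha\},\qquad \rho(\alpha)=\rho\cup\alpha^\rho .$$
Thus $\rho$ is an embedding of $G$ in $G^w$, with $W_u=\{u^\rho\}$.

**Observation 3.5.** *If $\nu\cup\pi$ is a matching of $G$, then $\rho(\nu\cup\pi)$ can be computed from $\rho(\nu)$ and $\pi$ without knowing $\rho$.*

Indeed, the cloud of $u$ is fully covered by $\rho(\nu)$ if $u\in V(\nu)$, and otherwise its only uncovered vertex is $u^\rho$.

On the other hand, $\rho(\mu)$ does not reveal which of its edges belong to $\mu^\rho$. The next lemma makes this precise, and it is the only place where we use the distribution of $\rho$. For a matching $\sigma$ of $G$ and a vertex set $U\supseteq V(\sigma)$, say that a matching $\mu$ *fits* $(\sigma,U)$ if the edges of $\mu$ that touch $U$ are exactly those of $\sigma$.

**Lemma 3.6.** *Fix $r\ge1$, a finite set $\mathcal A$ of advice strings, and a function $f$. Call $\rho$ decodable if there are a matching $\sigma$ of $G$ with $r$ edges, a set $U\supseteq V(\sigma)$ with $|U|\le 8r$, and $a\in\mathcal A$, such that*
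$$f(\rho(\mu),a)=\sigma^\rho\quad\text{for every $\mu$ that fits $(\sigma,U)$.}$$
*Then a random restriction is decodable with probability at most $|\mathcal A|\,(2^{32}/w)^r$.*

*Proof.* Independently of $\rho$, choose a uniformly random set $X$ of edges of $G$. Let $\mu$ consist of the edges of $X$ that touch no other edge of $X$. Consider the event $\mathcal E$ that, for some $a\in\mathcal A$, the value $f(\rho(\mu),a)$ is a set of $r$ edges of $\mu^\rho$.

Fix a decodable $\rho$ together with its $\sigma$ and $U$. At most $32r$ edges touch $U$. With probability at least $2^{-32r}$, those among them that lie in $X$ are exactly the edges of $\sigma$. Then $\mu$ fits $(\sigma,U)$ and $\mathcal E$ occurs. Hence
$$\Pr[\mathcal E]\ge 2^{-32r}\Pr[\rho\text{ is decodable}].$$

Now condition instead on $\mu$ and on $y=\rho(\mu)$. The matching $y$ has $w+1$ edges above each edge of $\mu$, and $w$ above every other edge. The restrictions $\rho'$ with $\rho'(\mu)=y$ are exactly those obtained by deleting from $y$ one edge above each edge of $\mu$. So $\mu^\rho$ contains one uniformly random edge from each of these groups of $w+1$, independently. For each $a$, the value $f(y,a)$ is fixed, and a fixed set of $r$ edges lies in $\mu^\rho$ with probability at most $(w+1)^{-r}$. Thus $\Pr[\mathcal E]\le|\mathcal A|\,w^{-r}$. ∎

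## 4. The switching lemma

Here and in Section 6, $G$ is any graph of maximum degree at most 4. The parameters $s,t,\ell$ are positive integers, and $A=2^{49}$.

A *$t$-DNF* is an ordered list $D$ of matchings of $G^w$, called *terms*, each with at most $t$ edges. A tree $T$ on $G$ *represents $D$ under $\rho$* if, whenever $T(\alpha)$ is defined, it equals 1 exactly when $\rho(\alpha)$ contains a term of $D$. It represents $D$ under $\rho$ *given $\beta$* if this holds for all matchings $\alpha\supseteq\beta$.

**Lemma 4.1.** *Let $D$ be a $t$-DNF, let $w\ge At$, and let $\rho$ be a random restriction. Except with probability less than $4^{-s}$, some tree of depth at most $2s$ represents $D$ under $\rho$.*

We use the canonical decision tree. For later use we let it start from any matching $\beta$ of $G$, although Lemma 4.1 only needs $\beta=\emptyset$. Put $\alpha_1=\beta$. Stage $j$ is as follows.

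1. If no term is compatible with $\rho(\alpha_j)$, answer 0. Otherwise let $\tau_j$ be the first compatible term.
2. The edges of $\tau_j\setminus\rho(\alpha_j)$ join uncovered vertices. So they form $\sigma_j^\rho$ for a matching $\sigma_j$ of $G$ that is vertex-disjoint from $\alpha_j$. If $\sigma_j$ is empty, answer 1.
3. Query all vertices of $\sigma_j$. Let $\pi_j$ be the set of answers, and put $\alpha_{j+1}=\alpha_j\cup\pi_j$. If this is a matching, go to stage $j+1$. Otherwise stop with an arbitrary label.

The tree is finite, since each stage covers new vertices. When it is run on a matching $\alpha\supseteq\beta$, all the $\alpha_j$ are contained in $\alpha$. Hence it represents $D$ under $\rho$ given $\beta$.

A *trace* of $D$ from $\beta$ is a sequence $\sigma_1,\pi_1,\dots,\pi_{g-1},\sigma_g$, with $\sigma_g\neq\emptyset$, produced by the first $g$ stages along some path. Its *length* is $r=\sum_j|\sigma_j|$. If no trace has length more than $s$, the tree has depth at most $2s$.

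To a trace we associate
$$\sigma=\bigcup_{j\le g}\sigma_j,\qquad U=V(\sigma)\cup\bigcup_{j<g}V(\pi_j).$$
Each $\sigma_j$ is vertex-disjoint from $\alpha_j$, which covers the vertices of all earlier $\sigma_i$. So $\sigma$ is a matching with $r$ edges, and $|U|\le4r$. For $j<g$, the edges of $\pi_j$ touch $\sigma_j$ and so are new edges of the matching $\alpha_{j+1}$. Hence $U$ is disjoint from $V(\beta)$.

**Lemma 4.2.** *There is a procedure, depending on $D$ but not on $\rho$ or $\beta$, with the following property. Each trace of length $r$ from $\beta$ has an advice string $a\in[32t]^r$ such that, for every matching $\mu\supseteq\beta$ that fits $(\sigma,U)$, the procedure computes $\sigma^\rho$ and $U$ from $\rho(\mu)$ and $a$.*

*Proof.* Fix orderings of all vertices and edges. The advice goes through $\sigma_1,\dots,\sigma_g$ in turn. For each edge of $\sigma_j$ it records

- the position of its live copy in $\tau_j$;
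- whether it is the last edge of $\sigma_j$;
- the answers at its two ends, which are arbitrary if $j=g$.

This gives $t\cdot2\cdot4^2=32t$ possibilities per edge.

For $j\le g$, define
$$\mu_j=\Big(\mu\setminus\bigcup_{i<j}\sigma_i\Big)\cup\bigcup_{i<j}\pi_i .$$
An edge of $\mu$ that touches one of $\pi_1,\dots,\pi_{j-1}$ touches $U$, and so belongs to some $\sigma_i$. We must have $i<j$, because $\sigma_i$ is vertex-disjoint from $\alpha_i$. Thus $\mu_j$ is a matching, and it contains $\alpha_j\cup\sigma_j$.

The procedure starts with $\rho(\mu_1)=\rho(\mu)$. Suppose that it has found $\rho(\mu_j)$. This matching contains $\tau_j$. It contains no earlier term, since those are incompatible with its subset $\rho(\alpha_j)$. So the procedure finds $\tau_j$ as the first term contained in $\rho(\mu_j)$.

The advice now identifies $\sigma_j^\rho$, and hence $\sigma_j$. If $j<g$, it also gives $\pi_j$. The procedure then deletes $\sigma_j^\rho$ to get $\rho(\mu_j\setminus\sigma_j)$, and obtains $\rho(\mu_{j+1})$ by Observation 3.5. When the advice runs out, it knows $\sigma^\rho$ and $U$. ∎

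*Proof of Lemma 4.1.* By Lemmas 4.2 and 3.6, a trace of length $r$ from $\emptyset$ exists with probability at most $(2^{37}t/w)^r\le4^{-r}$. The sum over $r>s$ is less than $4^{-s}$. ∎

## 5. The lower bound for proof size

**Theorem 5.1.** *For every odd $n\ge3$ and every $d\ge1$, any depth-$d$ Frege refutation of $\mathrm{PHP}_n$ has size $\exp(\Omega(n^{1/d}))$. The implied constant does not depend on $d$.*

*Proof.* Take a refutation of size $S$, and put $s=\lceil\log S\rceil$. Let $t_0=10$ and $t_1=\dots=t_d=10s$. Define
$$k_d=3(ct_d+1),\qquad k_i=36At_i\,k_{i+1}\quad(0\le i<d).$$
Then $6k_0\le(C\log S)^d$ for a constant $C$. It suffices to derive a contradiction from $n>6k_0$.

For $i=0,\dots,d$ we construct a $t_i$-evaluation on $B_{k_i}$ of all subformulas of the refutation that have depth at most $i$. Lemma 3.1 gives the case $i=0$.

Given the evaluation for some $i<d$, put $G=B_{k_{i+1}}$ and $w=At_i$. Use Lemma 3.3 to move the evaluation to $G^w$, and call the resulting trees $T_E$. For each disjunction $F$ of depth $i+1$, let $D_F$ list the 1-branches of the trees $T_E$ of its disjuncts. This is a $t_i$-DNF. There are at most $S$ such formulas. So by Lemma 4.1 there is a restriction $\rho$ under which every $D_F$ is represented by a tree $T'_F$ of depth at most $2s$.

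Give these trees to the new disjunctions, and give each formula $E$ of depth at most $i$ the tree $T'_E=T_E|_\rho$. New negations get their trees from condition 2. The matching $\rho(\alpha)$ contains a term of $D_F$ exactly when $T'_E(\alpha)=1$ for some disjunct $E$ of $F$. Hence condition 3 holds for $F$, and we have a $t_{i+1}$-evaluation on $G$.

After $d$ steps, the whole refutation has a $t_d$-evaluation on $B_{k_d}$. Lemma 3.3 moves it to $K_{ct_d+1,ct_d}$, contradicting Lemma 2.4. ∎

In particular, refutations of polynomial size need depth $\Omega(\log n/\log\log n)$.

## 6. Multi-switching

To treat many DNFs together, we apply the procedure of Lemma 4.2 several times in a row.

**Lemma 6.1.** *Consider at most $2^\ell$ $t$-DNFs, let $w\ge At$, and let $\rho$ be a random restriction. Except with probability less than $4^{-s}$, there is a tree $Q$ on $G$ of depth at most $4s$ with the following property. For each branch $\gamma$ of $Q$, each of the DNFs is represented under $\rho$ given $\gamma$ by a tree of depth at most $2\ell$.*

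*Proof.* We build $Q$ in rounds, starting from $\beta_1=\emptyset$. In round $i$, stop if none of the DNFs has a trace from $\beta_i$ of length more than $\ell$. The canonical trees from $\beta_i$ then have depth at most $2\ell$, as required.

Otherwise choose such a trace. Let $r_i>\ell$ be its length, and let $(\sigma^i,U^i)$ be its associated pair. Query all vertices of $U^i$, and add the answers to $\beta_i$ to form $\beta_{i+1}$. These need not agree with the answers inside the trace. If $\beta_{i+1}$ is a matching, go to the next round. If not, stop, as this path is not a branch.

Round $i$ makes at most $4r_i$ queries. So if $Q$ has depth more than $4s$, some path has rounds $1,\dots,h$ with $r=r_1+\dots+r_h>s$. Put
$$\sigma=\bigcup_{i\le h}\sigma^i,\qquad U=V(\beta_h)\cup\bigcup_{i\le h}U^i .$$
The set $U^i$ is disjoint from $V(\beta_i)$, which contains $U^1,\dots,U^{i-1}$. Hence the sets $U^i$ are pairwise disjoint, and $\sigma$ is a matching with $r$ edges. Every edge of $\beta_h$ touches some $U^i$, so $|U|\le8r$.

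The advice consists of

- the lengths $r_1,\dots,r_h$, with at most $2^r$ possibilities;
- the DNF chosen in each round, with at most $2^{\ell h}\le2^r$ possibilities;
- the advice of Lemma 4.2 for all the traces, with $(32t)^r$ possibilities;
- the answers in rounds $1,\dots,h-1$, padded to a string in $[4]^{4r}$.

For a given $r$, there are at most $(2^{15}t)^r$ possibilities in total.

Let $\mu$ fit $(\sigma,U)$. For $i\le h$, put
$$\mu_i=\Big(\mu\setminus\bigcup_{j<i}\sigma^j\Big)\cup\beta_i .$$
An edge of $\mu$ that touches $\beta_i$ lies in $\sigma$, and hence in some $\sigma^j$ with $j<i$. So $\mu_i$ is a matching that contains $\beta_i$. It fits $(\sigma^i,U^i)$, since $U^i$ is a subset of $U$ that avoids $V(\beta_i)$ and all other $U^j$.

Lemma 4.2 therefore recovers $(\sigma^i)^\rho$ and $U^i$ from $\rho(\mu_i)$ and the advice. If $i<h$, we delete $(\sigma^i)^\rho$, read the answers at $U^i$ from the advice, and obtain $\rho(\mu_{i+1})$ by Observation 3.5. Starting from $\rho(\mu_1)=\rho(\mu)$, this recovers all of $\sigma^\rho$.

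By Lemma 3.6, the probability that $Q$ has depth more than $4s$ is at most $\sum_{r>s}(2^{47}t/w)^r<4^{-s}$. ∎

## 7. The lower bound for the number of lines

**Theorem 7.1.** *There is a constant $C$ such that the following holds for all odd $n\ge3$, all $d\ge1$ and all $M,N\ge2$. If $\mathrm{PHP}_n$ has a depth-$d$ Frege refutation with $N$ lines, each of size at most $M$, then*
$$n\le C^d(\log M)^{d-1}\log(MN).$$

*Proof.* An *$(s,t)$-evaluation* is an $(s+t)$-evaluation together with a *common tree* $P$ of depth at most $s$. We require that for each branch $\beta$ of $P$ and each evaluated formula $F$ there is a tree $T_{F,\beta}$ of depth at most $t$ with
$$T_F(\alpha)\simeq T_{F,\beta}(\alpha)\quad\text{for all matchings }\alpha\supseteq\beta .$$

Put $\ell=\lceil\log M\rceil$ and $L=\lceil\log N\rceil$. Let $t_0=10$, $t_1=\dots=t_d=10\ell$ and $s_i=(5^i-1)L$. Define
$$k_d=3\big(c(s_d+t_d)+1\big),\qquad k_i=36At_i\,k_{i+1}\quad(0\le i<d).$$
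Then $6k_0\le C^d(\log M)^{d-1}\log(MN)$ for a constant $C$. Suppose that $n>6k_0$.

For $i=0,\dots,d$ we give each line an $(s_i,t_i)$-evaluation on $B_{k_i}$ of its subformulas of depth at most $i$. All lines will have the same trees for the variables. For $i=0$, use Lemma 3.1 and a common tree without queries.

For the step from $i$ to $i+1$, put $G=B_{k_{i+1}}$ and $w=At_i$. Let $R$ be the embedding of $G^w$ in $B_{k_i}$ from Lemma 3.3. Consider a line and a branch $\beta$ of its common tree $P$. For each disjunction $F$ of depth $i+1$ in this line, let $D_{F,\beta}$ list the 1-branches of the trees $T_{E,\beta}|_R$, where $E$ ranges over the disjuncts of $F$. This gives a family of at most $2^\ell$ $t_i$-DNFs.

Since $B_{k_i}$ has maximum degree at most 4, there are at most $N4^{s_i}$ such families. By Lemma 6.1 with $s=s_i+L$, one restriction $\rho$ works for all of them. Fix a line, and let $Q_\beta$ be the tree that the lemma gives for the branch $\beta$.

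The new common tree $P'$ first simulates $P$ by running $(P|_R)|_\rho$. If the simulation follows a branch $\beta$ of $P$, it continues with $Q_\beta$. The depth of $P'$ is at most $s_i+4(s_i+L)=s_{i+1}$. Each branch $\beta'$ of $P'$ determines a branch $\beta\subseteq R(\rho(\beta'))$ of $P$ and a branch $\gamma\subseteq\beta'$ of $Q_\beta$.

For a formula $E$ of depth at most $i$, put
$$T'_E=(T_E|_R)|_\rho,\qquad T'_{E,\beta'}=(T_{E,\beta}|_R)|_\rho .$$
For $\alpha\supseteq\beta'$ we have $R(\rho(\alpha))\supseteq\beta$, so Lemma 2.2 gives
$$T'_E(\alpha)\simeq T_{E,\beta}|_R(\rho(\alpha))\simeq T'_{E,\beta'}(\alpha).\tag{2}$$

For a disjunction $F$ of depth $i+1$, let $T'_{F,\beta'}$ be a tree of depth at most $2\ell$ that represents $D_{F,\beta}$ under $\rho$ given $\gamma$. Form $T'_F$ by attaching these trees to the branches of $P'$, and label any other leaves arbitrarily.

If $T'_F(\alpha)$ is defined, then $\alpha$ contains some $\beta'$, and the value is 1 exactly when $\rho(\alpha)$ contains a term of $D_{F,\beta}$. By (2), this happens exactly when $T'_E(\alpha)=1$ for some disjunct $E$ of $F$. So condition 3 holds. Negations are handled by condition 2. The variables still have the same trees in all lines, since all lines use the same $R$ and $\rho$.

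After $d$ steps, every line has an $(s_d+t_d)$-evaluation on $B_{k_d}$. Lemmas 3.3 and 2.4 now give a contradiction. ∎

**Remark.** Since $\log(MN)\le2\log M\log N$, the theorem gives
$$\log N\ge \frac{n}{2(C\log M)^d}.$$
This implies $N\ge\exp(\Omega(n/(\log M)^{2d-1}))$ uniformly in $d$, which is the bound of [7] without the factors of $\log n$. Indeed, if $\log M\ge C$, then $C^d\le C(\log M)^{d-1}$. Otherwise the actual depth is at most $M<2^C$, and we can apply the theorem with a bounded value of $d$.

## 8. Final words

In the classical switching lemma for matchings, the advice must name the partner of a live pigeon among all live holes. This cost forces the instance to shrink polynomially at every step. In a blow-up, a live vertex has at most four live neighbors, so an answer costs two bits, while a live edge is hidden among $w+1$ edges. It is therefore enough to take $w=O(t)$.

The induction uses only two properties of the graphs $B_k$. They have bounded degree, and their blow-ups, as well as complete bipartite graphs, embed in moderately larger members of the family. The side length grows linearly in $w$, because there is one wire for each vertex rather than one route for each pair of vertices. This accounts for the exponent $1/d$ in place of $1/(2d-1)$.
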